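\documentclass[11pt]{article}
\usepackage{amsmath, amssymb, amsthm}

\newtheorem*{thm}{Theorem}
\newtheorem*{lem}{Lemma}
\newtheorem*{prp}{Proposition}
\newtheorem*{cor}{Corollary}
\newtheorem*{extlem}{Extension Lemma}
\newtheorem*{chlem}{Charging Lemma}

\begin{document}
\title{The least bipartite graphs of large odd-girth}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\noindent {\footnotesize {\bf Abstract} We prove that for every sufficiently
large odd $g$, a graph with $n$ vertices and odd-girth at least $g$ can be made
bipartite by deleting at most $n^2/g^2$ edges, and that its largest and
smallest eigenvalues add up to at most $(2-2\cos(\pi/g))n/g$. Only the balanced
blow-ups of the $g$-cycle attain these bounds. The first result answers a
question of Erd\H{o}s for large $g$.}

\section{Introduction}

Let $g$ be odd. A graph has odd-girth at least $g$ if none of its odd cycles
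has fewer than $g$ edges. The basic nonbipartite examples are the {\em balanced
blow-ups} of the cycle $C_g$, which consist of $g$ cocliques of equal size in
cyclic order, with all edges between consecutive ones. If such a graph has $n$
vertices, then it takes $n^2/g^2$ edge deletions to make it bipartite, and its
extreme adjacency eigenvalues satisfy
$$\lambda_{\max}+\lambda_{\min}=\gamma n,\qquad\mbox{where}\quad
\gamma=\frac{2-2\cos(\pi/g)}{g}.$$
We shall prove that for large $g$ these graphs are the unique ones that are
farthest from bipartite, in both senses. The same holds for the smallest
eigenvalue of the signless Laplacian.

Erd\H{o}s \cite{E} asked whether $n^2/g^2$ deletions always suffice. For $g=5$
this is his well-known conjecture on triangle-free graphs; see \cite{BCL}.
Estimates for large odd-girth were given by Bollob\'as, Erd\H{o}s, Simonovits,
and Szemer\'edi \cite{BESS} and by Koml\'os \cite{K}. We know of no earlier
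proof of the sharp constant for large $g$, even asymptotically.

The eigenvalue problem was studied for $g=5$ by Brandt \cite{B} and Csikv\'ari
\cite{C}. For growing $g$, Abiad, Taranchuk, and Van Veluw \cite{ATV} showed
that $(\lambda_{\max}+\lambda_{\min})/n=O(1/g)$. Yip improved this to
$O(\log^3g/g^3)$ (see \cite{W}), and Wang \cite{W} to
$(10/7+o(1))\log^2g/g^3$. Wang also obtained the bound $12/((g-1)(g-2)(g-3))$
for regular graphs, but left the order of magnitude for general graphs open.
The question for the signless Laplacian is due to Abiad, Kumar, and Pragada
(again see \cite{W}).

Our argument shares an elementary fact with the one by which Van Dam and Haemers \cite{DH}
characterized the generalized odd graphs, of which $C_g$ is the simplest. Below
the odd-girth, the even and the odd walks from a vertex do not meet. In
\cite{DH} this makes odd polynomials of low degree in the adjacency matrix
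vanish on the diagonal, and the predistance polynomials alternate in parity.
By \cite{W}, the resulting trace identities and the second moment cannot remove
the factor $\log^2g$. We apply the separation by parity to the walks
themselves, and give the edges lengths that depend on the degrees. The
following lemma then extends an eigenvector for the smallest eigenvalue of an
odd cycle to the whole graph. Here $\|t\|$ is the distance from $t$ to
$2\pi\mathbb Z$, and the {\em disc} is the closed unit disc in $\mathbb C$.

\begin{extlem}
Let $\Gamma$ be a graph with positive edge lengths $\ell$, let $T$ be a set of
vertices, and let $\theta:T\to\mathbb R$. Suppose that every walk with $m$
edges between vertices $y,y'\in T$ has length at least
$\|\theta(y)-\theta(y')-m\pi\|$. Then there is a map $F$ from the vertices to
the disc such that $F(y)=e^{{\rm i}\theta(y)}$ for $y\in T$, and
$|F(u)+F(v)|\le\ell(uv)$ for every edge $uv$.
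\end{extlem}

\noindent {\bf Proof.} Put $F=0$ on components that miss $T$. For any other
vertex $u$ and real $t$, let $H_t(u)$ be the minimum of
$\ell(W)-\|\theta(y)+m\pi-t\|$ over all walks $W$ from $u$ to a vertex
$y\in T$, where $m$ is the number of edges of $W$. This is continuous in $t$.
By the hypothesis and the triangle inequality, $H_t(y)=-\|\theta(y)-t\|$ for
$y\in T$. Prolonging a walk by an edge $uv$ changes its parity, so
$|H_t(u)-H_{t+\pi}(v)|\le\ell(uv)$. Define
$$F(u)=\frac14\int_0^{2\pi}H_t(u)e^{{\rm i}t}\,dt.$$
Since $\int_{-\pi}^{\pi}|t|e^{{\rm i}t}\,dt=-4$, this has the required values
on $T$. For an edge $uv$,
$$F(u)+F(v)=\frac14\int_0^{2\pi}\big(H_t(u)-H_{t+\pi}(v)\big)e^{{\rm i}t}\,dt.$$
The component of this number in any direction $\varphi$ is at most
$\frac14\ell(uv)\int_0^{2\pi}|\cos(t-\varphi)|\,dt=\ell(uv)$. Finally, replace
each $F(u)$ by the nearest point of the disc. This projection commutes with
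negation and does not increase distances. \qed
\medskip

The formula for $H_t$ is a signed form of McShane's extension \cite{McS}, and
using distances to the points of a circle as coordinates is familiar from
Gromov's work on fillings \cite{G}. We also use the random hyperplanes of
Goemans and Williamson \cite{GW}, the count of the neighbors of an odd cycle
from Andr\'asfai, Erd\H{o}s, and S\'os \cite{AES}, and optimization over the
simplex as in Motzkin and Straus \cite{MS} and Wilf \cite{Wi}.

\section{The basic inequality}\label{basic}

We work with graphs $\Gamma=(V,E)$ that have positive vertex weights $x_u$. We
write $x(S)$ for the weight of a set $S$, and $\Gamma(S)$ for the set of
vertices with a neighbor in $S$. We let $n=x(V)$, and $k(u)=\sum_{v\sim u}x_v$
is the degree of $u$. A blow-up of $C_g$ is now called balanced if its classes
have equal weight. An edge $uv$ has weight $x_ux_v$. Let $b(\Gamma)$ be the
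least total weight of the monochromatic edges in a $2$-coloring of $V$, and let
$$q(\Gamma)=\min_{f\ne0}\
\frac{\sum_{uv\in E}x_ux_v|f(u)+f(v)|^2}{\sum_u x_u|f(u)|^2},$$
where $f$ may be taken real or complex. For unit weights, $q(\Gamma)$ is the
smallest eigenvalue of the signless Laplacian.

Let $\Gamma$ have odd-girth at least $g$. Call $\Gamma$ {\em $1$-critical} if
$b(\Gamma)\ge n^2/g^2$, while $b(\Delta)\le x(\Delta)^2/g^2$ for each proper
induced subgraph $\Delta$. Call it {\em $2$-critical} if
$q(\Gamma)\ge\gamma n$. Both properties are invariant under scaling the
weights, and both imply that $\Gamma$ is not bipartite.

From now on $\Gamma$ is $p$-critical, with $p\in\{1,2\}$, and $g$ is large. Our
aim is to show that $\Gamma$ is a balanced blow-up of $C_g$. All implied
constants are absolute, and $o(1)$ tends to zero as $g\to\infty$, uniformly in
$\Gamma$.

Let $\psi(\alpha)=\alpha$ if $p=1$, and $\psi(\alpha)=2-2\cos\alpha$ if $p=2$.
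Given a map $F$ from $V$ to the disc, define the {\em cost} of an edge $uv$ by
$$c(uv)=\frac{\psi(\alpha_{uv})}{\psi(\pi/g)},\qquad\mbox{where}\quad
\alpha_{uv}=2\arcsin\frac{|F(u)+F(v)|}2 .$$
If $|F(u)|=|F(v)|=1$, then $\alpha_{uv}$ is the angle between $F(u)$ and
$-F(v)$. For $r=O(1)$,
\begin{equation}\label{cost}
|F(u)+F(v)|\le\pi r/g\quad\mbox{implies}\quad c(uv)\le(1+O(g^{-2}))\,r^p .
\end{equation}
Suppose that for each edge $uv$ its ends {\em pay} nonnegative amounts $c(u,v)$
and $c(v,u)$, with sum at least $c(uv)$. The {\em charge} of $u$ is then
$\varepsilon(u)=\sum_{v\sim u}x_vc(u,v)$.

\begin{chlem}
Let $K\subseteq V$, $s=x(K)$, and $z=n-s$. Suppose that $s\ge0.999g$, that
$|F|=1$ on $K\cup\Gamma(K)$, that $|F(u)+F(v)|\le0.001$ for all edges $uv$, and
that $\varepsilon(u)\le1.001$ for all $u\notin K$. Then
$$\frac{s(s-g)}g+0.03z\le\sum_{u\in K}x_u(\varepsilon(u)-1).$$
\end{chlem}

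\noindent {\bf Proof.} As $n=s+z$ and $s/g\ge0.99$, it is enough to prove that
\begin{equation}\label{enough}
sn/g\le\sum_{u\in K}x_u\varepsilon(u)+0.96z .
\end{equation}

Let $p=1$, and take an optimal $\pm1$-coloring $\chi$ of $\Gamma-K$. The map
$$re^{{\rm i}\varphi}\mapsto\big(\sin(\pi r/2)e^{{\rm i}\varphi},\,\cos(\pi r/2)\big)$$
sends the disc to the unit sphere of $\mathbb C\times\mathbb R$. It stretches
by $\pi/2$ radially and by $\sin(\pi r/2)/r\le\pi/2$ tangentially. Apply it to
$F(u)$, and multiply the last coordinate by $\chi(u)$; for $u\in K$ this
coordinate is zero. Now color $V$ by the sides of a random hyperplane through
the origin. An edge is monochromatic with probability $1/\pi$ times the angle
between the vector of one end and the negative of the vector of the other end.
For an edge meeting $K$, this probability is $\alpha_{uv}/\pi=c(uv)/g$. For an
edge of $\Gamma-K$ with $\chi(u)\ne\chi(v)$, it is at most
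$\frac\pi2c(uv)/g$. Hence
$$\frac{sn+sz}g=\frac{n^2-z^2}g\le g\big(b(\Gamma)-b(\Gamma-K)\big)
\le\sum_{u\in K}x_u\varepsilon(u)+1.001\,\frac\pi2\,z .$$
This gives (\ref{enough}), because $1.001\frac\pi2-0.999<0.96$.

Let $p=2$. Let $\phi$ be the continuous function with $\phi(0)=0$ that has
slopes $0.97$, $1.03$, and $1$ on the successive thirds of $[0,1]$, so that
$\phi(1)=1$. The map $re^{{\rm i}\varphi}\mapsto\phi(r)e^{{\rm i}\varphi}$ has
Lipschitz constant $1.03$ on the disc, and $0.97$ on the part where $r\le1/3$.
Let $f(u)$ be the image of $F(u)$ under this map. Put $m_u=1$ for $u\in K$. For
$u\notin K$, put $m_u=0.97^2$ if $|F(u)|\le0.33$, and $m_u=1.03^2$ otherwise.
Every edge $uv$ then satisfies
$|f(u)+f(v)|^2\le\min(m_u,m_v)\,c(uv)\,g\gamma$. Since
$q(\Gamma)\ge\gamma n$, we obtain
$$\frac ng\sum_ux_u|f(u)|^2\le\sum_ux_um_u\varepsilon(u).$$
Now $|f|=1$ on $K$, and for $u\notin K$ we have
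$$m_u\varepsilon(u)-\tfrac ng|f(u)|^2\le
\max\big(1.001\cdot0.97^2,\ 1.001\cdot1.03^2-0.999\cdot0.32^2\big)<0.96 .$$
Again (\ref{enough}) follows. \qed
\medskip

To make $|F|=1$ where it is needed, we pass to $F_\rho=F/\max(|F|,\rho)$, for
some $\rho\le1$. As the projection onto a disc does not increase distances,
\begin{equation}\label{proj}
|F_\rho(u)+F_\rho(v)|\le\frac{|F(u)+F(v)|}{\max\big(\rho,\,\min(|F(u)|,|F(v)|)\big)} .
\end{equation}

\section{The approximate characterization}\label{approx}

For a vertex $u$, let $\kappa=\kappa(u)=k(u)/2$, and define
$$w(u)=\min\left(\Big(\frac2{1+\kappa}\Big)^{2/p},\ \frac52\right),\qquad
\sigma(u)=\Big(\frac{\kappa-1}{\kappa+1}\Big)^2 .$$
These quantities satisfy
\begin{equation}\label{w}
\kappa w^p\le1-\sigma,\qquad |w-1|\le3\sqrt\sigma,\qquad
\kappa\ge1+p(1-w)+\tfrac12(1+\kappa)\sigma .
\end{equation}
The first two follow from $4\kappa/(1+\kappa)^2=1-\sigma$ and
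$2/(1+\kappa)=1\pm\sqrt\sigma$. For the third, if $w<5/2$, then
$\kappa-1-p(1-w)$ equals $(\kappa+2)\sigma$ for $p=1$ and $(\kappa+1)\sigma$
for $p=2$. If $w=5/2$, then $p=1$ and the right side is at most $\kappa/2$.

Consider the minimum of $\sum_{v\in C}w(v)$ over the odd cycles $C$. When the
weights are scaled, it varies continuously. It tends to zero as the weights
grow, and to at least $2g$ as they shrink. So we may assume that it equals $g$.
Fix a cycle $C=v_0v_1\dots v_{L-1}$ that attains it, and give the edges the
lengths
$$\ell(uv)=\frac\pi g\cdot\frac{w(u)+w(v)}2\le\frac{5\pi}{2g}.$$
The parity of a walk always refers to its number of edges. Then $C$ has length
$\pi$, and every odd closed walk has length at least $\pi$, as it contains an
odd cycle. Two distinct vertices of $C$ divide $C$ into an even and an odd arc.
A walk between them forms an odd closed walk with the arc of the opposite
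parity. This proves the following.
\begin{itemize}
\item[(A)] A walk between two distinct vertices of $C$ is at least as long as
the arc of the same parity between them. Equivalently, the sum of $w$ over its
interior is at least that over the interior of this arc.
\end{itemize}
Let $\theta(v_j)$ be $j\pi$ plus the length of the path $v_0\dots v_j$. By (A)
and the bound for odd closed walks, the extension lemma applies with $T=V(C)$.
Let $F$ be the resulting map, and let $\rho=1-5\pi/g$. On the set $U$ of
vertices within two edges of $C$ we have $|F|\ge\rho$, so $|F_\rho|=1$. By
(\ref{cost}), (\ref{proj}), and convexity, the costs of $F_\rho$ are covered if
each vertex $u$ pays $(1+O(1/g))w(u)^p/2$ for each of its edges. By (\ref{w}),
the charges are then
\begin{equation}\label{charge}
\varepsilon(u)\le1-\sigma(u)+O(1/g).
\end{equation}

Next we need a heavy set $K$. Call $I\subseteq V(C)$ {\em sparse} if no vertex
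of $\Gamma$ has three neighbors in $I$. For sparse $I$, let $a(I)$ be the
weight of the set of vertices with exactly one neighbor in $I$. Then
$x(\Gamma(I))=\sum_{v\in I}\kappa(v)+\frac12a(I)$, so (\ref{w}) gives
\begin{equation}\label{mass}
x(\Gamma(I))\ge g-(1+p)(g-|I|)+R(I),
\end{equation}
where
$$R(I)=p\sum_{v\in V(C)\setminus I}w(v)
+\frac12\sum_{v\in I}(1+\kappa(v))\sigma(v)+\frac12a(I).$$

Sparse sets are found by parity. Given a walk $u_0\dots u_m$, let the {\em
level} of an index $j$ be the least number of edges in a walk in $\Gamma$ from
$u_0$ to $u_j$ that has the parity of $j$. Consecutive levels differ by one, so
all integers from $0$ to the level of $m$ occur. If $j,j'$ have equal parity
and $u_j,u_{j'}$ have a common neighbor, then their levels differ by at most
two. Therefore:
\begin{itemize}
\item[(B)] Three vertices whose indices have equal parity and distinct levels
have no common neighbor.
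\end{itemize}

\begin{lem}
We have $n=g+O(1)$, and the following are $O(1)$: the maximum degree of
$\Gamma$, the sums $\sum_{u\in V}x_u\sigma(u)$ and $\sum_{v\in C}\sigma(v)$,
and the weight of the set of vertices with fewer than two neighbors on $C$.
\end{lem}

\noindent {\bf Proof.} Among the odd arcs of $C$ whose ends have a common
neighbor, take one with the fewest edges, say $u_0\dots u_m$. Such arcs exist,
for instance with $L-2$ edges. The level of $m$ is at least $g-2$, by the
odd-girth. Let $I$ consist of one vertex of this arc for each of the levels
$0,\dots,g-2$. Suppose that three vertices of $I$ have a common neighbor. By
(B), their indices include two pairs of opposite parity. One of these pairs is
not $\{0,m\}$, which contradicts the choice of the arc. Thus $I$ is sparse.

Let $K=\Gamma(I)$. Then $s\ge g-3+R(I)$ by (\ref{mass}), and the charging lemma
for $F_\rho$ together with (\ref{charge}) gives
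$$\frac{s(s-g)}g+0.03z+\sum_{u\in K}x_u\sigma(u)\le O(s/g).$$
Hence $s=g+O(1)$, and then $z$, $R(I)$, and $\sum_{u\in V}x_u\sigma(u)$ are all
$O(1)$. So $n=g+O(1)$, and the vertices with fewer than two neighbors on $C$
have weight at most $z+a(I)=O(1)$.

Since $(1+\kappa)\sigma=(\kappa-1)^2/(\kappa+1)$, the bound on $R(I)$ shows
that the vertices of $I$ have degree $O(1)$. So $w$ is bounded away from zero
on $I$. For any vertex $v$, let $I_v$ be the set of vertices of $I$ that share
a neighbor with $v$. Two of these are joined by a walk with four edges, so by
(A) they are joined by an arc whose interior has $w$-sum at most $15/2$. Thus
$|I_v|=O(1)$, and $k(v)\le z+\sum_{u\in I_v}k(u)=O(1)$.

Now $w$ is bounded away from zero on all of $V$. From $R(I)=O(1)$ we then get
$|V(C)\setminus I|=O(1)$, and so $\sum_{v\in C}\sigma(v)=O(1)$. \qed
\medskip

With this information we can repeat the argument, with an error $o(1)$ in place
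of $O(1)$.

\begin{lem}
The cycle $C$ has exactly $g$ vertices, each of degree $2+o(1)$. Moreover,
$n=g+o(1)$, and the vertices with fewer than two neighbors on $C$ have total
weight $o(1)$.
\end{lem}

\noindent {\bf Proof.} We first find a sparse set of size $g$. By the previous
lemma and (\ref{w}), all but $O(1)$ vertices of $C$ have $w>5/6$. Renumber $C$
so that this holds for $v_{L-3},v_{L-2},v_{L-1},v_0,v_1,v_2$. Suppose that
$v_j,v_{j'}$ have a common neighbor, where $0\le j<j'<L$ and $j'-j$ is odd. The
even arc between them contains the edge $v_{L-1}v_0$, and by (A) its interior
has $w$-sum at most $5/2$. So it has fewer than three interior vertices, and
$\{j,j'\}$ is $\{0,L-2\}$ or $\{1,L-1\}$.

In the closed walk $v_0\dots v_{L-1}v_0$, the index $L$ has level at least $g$.
Let $I$ consist of one vertex for each of the levels $0,\dots,g-1$. Three
vertices of $I$ with a common neighbor would, by (B), give two intersecting
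pairs of indices of opposite parity. The two pairs found above are disjoint, so
$I$ is sparse. For $K=\Gamma(I)$, inequality (\ref{mass}) now reads
$s\ge g+R(I)$.

Next we show that $\delta(u)=1-|F(u)|$ satisfies
\begin{equation}\label{loss}
\sum_{u\in U}x_u\delta(u)=o(1).
\end{equation}
As $\delta=O(1/g)$ on $U$, the vertices with fewer than two neighbors on $C$
contribute $O(1/g)$. Let $u$ have two neighbors $y,y'$ on $C$. Let $\alpha$ be
the length of the even arc between them, and let $u'$ be the vertex that
follows $y$ on this arc. By (A) and (\ref{w}), the walk $yuy'$ has length
$\alpha+\pi t_u/g$, where
$$0\le t_u\le w(u)-w(u')\le3\sqrt{\sigma(u)}+3\sqrt{\sigma(u')}.$$
In particular $\alpha=O(1/g)$. The points $F(y)$ and $F(y')$ lie on the unit
circle, at distance $2\sin(\alpha/2)=\alpha-O(g^{-3})$. Their distances to
$-F(u)$ add up to at most $\alpha+\pi t_u/g$. So $-F(u)$ lies in an ellipse
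with these two points as foci and with semi-minor axis
$O(\sqrt{t_u}/g+g^{-2})$. It is therefore within this distance of the segment
between the foci, whose points have modulus $1-O(g^{-2})$. Hence
$$\delta(u)=O(\sqrt{t_u}/g+g^{-2}).$$
The vertices $u$ with $u'=v_j$ are adjacent to $v_{j-1}$ or $v_{j+1}$, so they
have total weight $O(1)$. The previous lemma thus gives $\sum x_ut_u^2=O(1)$.
By H\"older's inequality, $\sum x_u\sqrt{t_u}=O(g^{3/4})$, and (\ref{loss})
follows.

By (\ref{cost}) and (\ref{proj}), the costs of $F_\rho$ remain covered if each
$u\in K$ pays only $(1+O(\delta(u)+\delta(v)+g^{-2}))w(u)^p/2$ for the edge
$uv$, while the other vertices pay as before. As the degrees are bounded, the
charging lemma yields
$$\frac{s(s-g)}g+0.03z\le O\Big(\sum_{u\in U}x_u\delta(u)\Big)+O(1/g)=o(1).$$
Because $s\ge g+R(I)$, it follows that $s-g$, $z$, and $R(I)$ are $o(1)$. Since
$w$ is bounded away from zero, this forces $I=V(C)$. The other assertions can
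be read off from the definition of $R(I)$. \qed

\section{The exact characterization}\label{exact}

We now know that $C$ is a shortest odd cycle, and we take indices modulo $g$.
If a vertex has more than one neighbor on $C$, then these neighbors are
$v_{j-1}$ and $v_{j+1}$ for some $j$, since otherwise there is a shorter odd
cycle. Let $T_j$ be the set of common neighbors of $v_{j-1}$ and $v_{j+1}$. Let
$T$ be the union of the $T_j$, let $\tau=x(T)$, and let $a$ be the weight of
the set of vertices with exactly one neighbor on $C$. By the last lemma,
$\tau=g+o(1)$ and $n-\tau=o(1)$.

Consider a walk with $m$ edges from $y\in T_j$ to $y'\in T_{j'}$. Let
$h\in\{0,\dots,g\}$ be the number of edges of the arc from $v_j$ to $v_{j'}$
that has the parity of $m$; for $j=j'$, this is $0$ or $g$. We claim that
\begin{equation}\label{walk}
m\ge h\ \ \mbox{if }h\le g-2,\qquad m\ge h-2\ \ \mbox{if }h\ge g-1.
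\end{equation}
Indeed, if $h\le g-2$, then we can replace the ends of the complementary arc by
$y'$ and $y$, to get a walk with $g-h$ edges between them. If $h\ge g-1$, then
there is such a walk with $g-h+2$ edges. In both cases it closes the given walk
to an odd closed walk, which has at least $g$ edges.

For $m=1$, (\ref{walk}) says that edges within $T$ join consecutive classes.
For $m=2$, it implies that the neighbors in $T$ of any given vertex lie in
$T_{j-1}\cup T_{j+1}\subseteq\Gamma(v_j)$ for some $j$. So all degrees are at
most $2+o(1)$. Moreover, (A) shows that $w(u)\ge w(v_j)$ for $u\in T_j$. As
$w(v_j)<5/2$, this means that
\begin{equation}\label{twin}
k(u)\le k(v_j)\qquad(u\in T_j).
\end{equation}

We construct a second map, which is prescribed on all of $T$. Let
$\overline k=(2\tau+a)/g$ be the average of the $k(v_j)$, put
$r_j=k(v_j)/\overline k$, and let
$$\beta_j=\frac\pi g+(1-r_j)\frac{\psi(\pi/g)}{\psi'(\pi/g)}.$$
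Then $\beta_j=(1+o(1))\pi/g$ and $\sum_j\beta_j=\pi$. As $\log\psi$ is concave,
\begin{equation}\label{tangent}
\frac{\psi(\beta_j)}{\psi(\pi/g)}\le e^{1-r_j}\le\frac1{r_j},
\end{equation}
and the last inequality is strict unless $r_j=1$. Give $\theta$ the value
$\theta_j$ on $T_j$, where
$\theta_{j+1}=\theta_j+\pi+\frac12(\beta_j+\beta_{j+1})$. This is consistent
modulo $2\pi$, because $g$ is odd. Give every edge the same length
$$\ell=\frac{g-1}{g-3}\max_j\beta_j=(1+o(1))\frac\pi g.$$
For a walk as in (\ref{walk}), we have
$\|\theta_j-\theta_{j'}-m\pi\|\le h\max\beta\le m\ell$. So the extension lemma
gives a map $G$ with $G=e^{{\rm i}\theta}$ on $T$. Let $\rho=1-2\ell$ and
$K=\Gamma(V(C))$, so that $s=\tau+a$. Then $G_\rho=G$ on $T$, and $|G_\rho|=1$
on $K\cup\Gamma(K)$.

Let each $u\in T_j$ pay $\psi(\beta_j)/(2\psi(\pi/g))=\frac12+o(1)$ for each of
its edges. As $\psi$ is convex near zero, this covers the costs of $G_\rho$ on
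the edges within $T$. The other edges cost at most $1+o(1)$, so it suffices
that the vertices outside $T$ pay $\frac12+o(1)$ per edge. Their charges are
then at most $1+o(1)$. For $u\in T$ we get $\varepsilon(u)\le\overline k/2$
from (\ref{twin}) and (\ref{tangent}). The charging lemma now says that
$$\frac{(\tau+a)(\tau+a-g)}g+0.03z\le
\tau\Big(\frac{\tau+a/2}g-1\Big)+o(1)\,a .$$
The terms $\tau(\tau-g)/g$ cancel, and what is left is
$(\frac12-o(1))a+0.03z\le0$.

Thus $a=z=0$, so $V=T$. Moreover, equality must hold above, so
$\varepsilon(u)=\overline k/2$ for all $u$. This requires equality in
(\ref{twin}), and $r_j=1$ for all $j$. The former shows that each vertex of
$T_j$ is adjacent to all of $T_{j-1}\cup T_{j+1}$. The latter shows that
$x(T_{j-1})+x(T_{j+1})$ is constant, so that $x(T_j)=x(T_{j+4})$. As $g$ is
odd, $\Gamma$ is a balanced blow-up of $C_g$.

Conversely, a balanced blow-up has $b=n^2/g^2$. Indeed, the edges between two
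consecutive classes have this weight, and deleting them leaves a bipartite
graph. No coloring does better, since a cycle obtained by choosing a vertex
from each class at random, proportionally to weight, always has a monochromatic
edge. It also has $q\le\gamma n$, as one sees by taking
$f=(-e^{\pi{\rm i}/g})^j$ on $T_j$. Finally, a graph with $b>n^2/g^2$ and as
few vertices as possible would be $1$-critical, so there is no such graph.
Consequently every graph with $b=n^2/g^2$ is $1$-critical. We have proved our
main result.

\begin{thm}
There is a constant $g_0$ such that the following holds for all odd
$g\ge g_0$. If $\Gamma$ is a vertex-weighted graph with total weight $n$ and
odd-girth at least $g$, then
$$b(\Gamma)\le\frac{n^2}{g^2}\qquad\mbox{and}\qquad
q(\Gamma)\le\frac{2-2\cos(\pi/g)}g\,n .$$
Both inequalities are strict unless $\Gamma$ is a balanced blow-up of $C_g$.
\end{thm}

For unit weights, these are the bound asked for by Erd\H{o}s and the bound for
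the signless Laplacian. General weights lead to the adjacency matrix.

\begin{cor}
Let $g\ge g_0$ be odd. A graph $\Gamma$ with $n$ vertices and odd-girth at
least $g$ satisfies $\lambda_{\max}+\lambda_{\min}\le\gamma n$, with equality
if and only if it is a balanced blow-up of $C_g$.
\end{cor}

\noindent {\bf Proof.} Let $A$ be the adjacency matrix and
$\mu=-\lambda_{\min}$. Let $M$ be the maximum of $x^{\top}(A-\mu I)x$ over the
nonnegative vectors $x$ with sum one. Taking an eigenvector for
$\lambda_{\max}$ shows that $M\ge(\lambda_{\max}-\mu)/n$.

Let $x$ attain the maximum, and let $\Delta$ be the subgraph induced on its
support, with weights $x$. The Lagrange conditions say that the degrees in
$\Delta$ are $k(u)=\mu x_u+M$. For real $f$, and $y_u=x_uf(u)$, it follows that
$$\sum_{uv\in E}x_ux_v(f(u)+f(v))^2=M\sum_ux_uf(u)^2+y^{\top}(A+\mu I)y .$$
As $A+\mu I$ is positive semidefinite, $M\le q(\Delta)\le\gamma$.

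If $\lambda_{\max}-\mu=\gamma n$, then the eigenvector used above has squared
norm $1/n$, so it is constant. Hence $\Gamma$ is regular, so with unit weights
$q(\Gamma)=\lambda_{\max}-\mu=\gamma n$, and the theorem applies. Conversely,
the extreme eigenvalues of a balanced blow-up are $2n/g$ and
$-2\cos(\pi/g)n/g$. \qed
\medskip

In particular, the maximum of $(\lambda_{\max}+\lambda_{\min})/n$ is asymptotic
to $\pi^2/g^3$.

We have not computed $g_0$, and the theorem says nothing about Erd\H{o}s'
question for small $g$, including $g=5$. For the eigenvalue bounds some
restriction on $g$ is necessary, as two generalized odd graphs show. The
Higman--Sims graph has $(\lambda_{\max}+\lambda_{\min})/n=7/50$ and beats
$C_5$, and the folded $7$-cube has ratio $1/32$ and beats $C_7$ (see \cite{Z}).
The argument of the corollary does apply for every $g$, however. For $g=5$ it
improves the constant $3-2\sqrt2\approx0.1716$ of \cite{B, C} to about
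$0.1596$.

\begin{prp}
A triangle-free graph with $n$ vertices satisfies
$\lambda_{\max}+\lambda_{\min}\le15n/94$.
\end{prp}

\noindent {\bf Proof.} Take $M$, $x$, and $\Delta$ as in the previous proof, so
that $q(\Delta)$ and all degrees of $\Delta$ are at least $M$. Replace each
vertex $u$ of $\Delta$ by a coclique of size $\lceil Nx_u\rceil$, and let
$N\to\infty$. The resulting graph is triangle-free and has $N+O(1)$ vertices.
On vectors that are constant on the cocliques, its signless Laplacian has
smallest eigenvalue $(q(\Delta)+o(1))N$. Its remaining eigenvalues are vertex
degrees. So all its eigenvalues are at least $(M-o(1))N$. By Balogh, Clemen,
Lidick\'y, Norin, and Volec \cite{BCLNV}, the smallest signless Laplacian
eigenvalue of a triangle-free graph is at most $15/94$ times its number of
vertices. Hence $M\le15/94$. \qed

\end{document}
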